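\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ev}{ev}

\title{\normalsize\textbf{Unobstructedness is Realizability for Tropical Curves in Abelian Varieties}}
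\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a tropical curve with a pair-of-pants decomposition in a tropical torus of any dimension, and suppose that its Lagrangian lift $L_V$ is spin. We prove that $L_V$ admits a rank one local system with a bounding cochain if and only if $V$ is the tropicalization of a curve in the mirror. No form of homological mirror symmetry is assumed. It follows that rigid curves of this kind in tropical abelian threefolds are realizable. In every dimension $n\geq 4$ we exhibit rigid curves which are not realizable and whose lifts are obstructed, disproving two conjectures of Hicks.
\end{abstract}

\section{Introduction}

A tropical curve $V$ in the common base of a mirror pair $X^A\to Q\leftarrow X^B$ poses two lifting problems.
\begin{description}
\item[$B$-side:] Is $V$ the tropicalization of a curve in $X^B$?
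\item[$A$-side:] Does the Lagrangian lift $L_V\subset X^A$ admit a bounding cochain?
\end{description}
Either problem can be attacked order by order, and either can be obstructed. We show that, when $Q$ is a torus, the two problems have the same answer.

\subsection{Background: the two lifting problems}

Let $N$ be a lattice of rank $n$ with dual $M$, let $\Gamma\subset N_\RR$ be a full lattice, and put $Q=N_\RR/\Gamma$. Tropical abelian varieties are of this form, but we will not need a polarization. Let $\Lambda$ be the Novikov field over $\CC$, with valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. The mirror pair is
\[
X^A=Q\times M_\RR/M,\qquad X^B=\Hom(M,\Lambda^*)/T^\Gamma ,
\]
where $T^q$ denotes the character $m\mapsto T^{\langle m,q\rangle}$. The projection $\pi_A:X^A\to Q$ has Lagrangian fibers $F_q$ with $H_1(F_q)=M$. We write points of $X^B$ as $z=T^q\xi$ with $q\in Q$ and $\xi\in\Hom(M,\Lambda_0^\times)$, and set $\trop(z)=q$. Thus a point of $X^B$ is a fiber $F_q$ with a local system $\xi$.

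A tropical curve $V\subset Q$ has a \emph{pair-of-pants decomposition} if it is trivalent, all its weights are one, and at each vertex two of the primitive edge directions extend to a basis of $N$. We write $u_e$ for the primitive direction of an oriented edge $e$. A \emph{realization} of $V$ is a closed analytic curve in $X^B$ whose tropicalization is $V$, weights included. If one exists, $V$ is \emph{$B$-realizable}. The curve $V$ is \emph{rigid} if its edge lengths cannot be varied inside $Q$. Explicitly, the only numbers $\delta_e$ with $\sum_e\gamma(e)\delta_eu_e=0$ for all cycles $\gamma=\sum\gamma(e)e$ are $\delta_e=0$.

Realizability is not automatic; see \cite{Spe14,Kat12} for obstructions in $\RR^n$ and \cite{Nis20} for abelian surfaces. On the other hand, a Lagrangian lift $L_V$ always exists \cite{Mik19,Mat21,MR20,Hic22}. Hicks conjectured, for curves in $\RR^n$, that $L_V$ is unobstructed exactly when $V$ is $B$-realizable \cite[\S1.1]{Hic22}. He derived realizability from unobstructedness under an assumption on family Floer theory, and treated abelian surfaces without that assumption. The result that we extend is the following.

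\medskip
\noindent\textbf{Theorem} (\cite[Theorem B]{Hic25})\textbf{.} \emph{If $Q$ is a tropical abelian threefold and $V\subset Q$ is a rigid tropical curve with a pair-of-pants decomposition, then $L_V$ is unobstructed.}
\medskip

Conjectures 1.2 and 1.3 of \cite{Hic25} predict, respectively, that such rigid curves have unobstructed lifts and are $B$-realizable in tropical abelian varieties of every dimension.

\subsection{Summary of Results}

Our main theorem has no hypothesis on dimension or rigidity.

\begin{mainthm}\label{thm:main}
Let $V\subset Q$ be a connected tropical curve with a pair-of-pants decomposition, and let $L_V$ be a Lagrangian lift equipped with a spin structure. The following are equivalent.
\begin{enumerate}
\item For some rank one $\CC^*$-local system, $L_V$ is unobstructed by a bounding cochain.
\item $V$ is $B$-realizable.
\end{enumerate}
\end{mainthm}

The spin structure is needed to define the Floer algebra, and always exists when $n\leq 3$. Theorem~\ref{thm:main} lets us decide both conjectures.

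\begin{maincor}\label{cor:three}
A rigid tropical curve with a pair-of-pants decomposition in a tropical abelian threefold is $B$-realizable.
\end{maincor}

\begin{mainthm}\label{thm:counter}
For every $n\geq4$ there are a tropical abelian variety $Q$ of dimension $n$ and a rigid tropical curve $V\subset Q$ with a pair-of-pants decomposition such that $V$ is not $B$-realizable, and $L_V$ is spin but is obstructed for every spin structure and every rank one $\CC^*$-local system.
\end{mainthm}

\subsubsection*{From bounding cochains to curves}
The realization is the set of fibers with local system that have nonzero Floer cohomology with $L_V$. This strategy is due to Hicks \cite{Hic22}, who computed the image of this set in $Q$. Its analyticity comes from Fukaya's trick \cite{Fuk10}, used as in \cite{Abo14} and \cite[Proposition 5.9]{SS21}. We carry out this argument in the presence of a bounding cochain and show that the resulting curve has multiplicity one.

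\subsubsection*{From curves to bounding cochains}
This direction is the main new point. We cut $L_V$ along one torus for each edge, and ask for a bounding cochain whose Floer support meets a given realization at one marked point on each edge. The obstruction at each order then becomes a \emph{relative} class, with one component for each vertex. These components can be computed on the cover of $L_V$ that lies over the universal covering tree of $V$. On that cover a bounding cochain always exists, and its support is a genus zero curve. A cross-ratio estimate comparing this curve with the given one shows that every component vanishes.

Section~\ref{sec:A} sets up Floer theory over the tree, and Section~\ref{sec:B} proves the estimate. Theorem~\ref{thm:main} and Corollary~\ref{cor:three} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:counter} in Section~\ref{sec:ex}.

\subsection{Limitations}
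Like \cite{Hic25}, we rely on the de Rham version of the Lagrangian Floer theory of Fukaya, Oh, Ohta and Ono. Section~\ref{sec:floer} lists what we take from it. Our base is compact, so Theorem~\ref{thm:main} is the analogue for tori of the conjecture in \cite{Hic22}; we do not treat the noncompact Lagrangians of the original conjecture. We also do not treat lifts that are not spin, or curves with higher weights.

\section{$A$-side: Floer Theory over a Tree}\label{sec:A}

We first fix our model for $L_V$ and recall the Floer theory that we need. We then localize this theory near $V$, lift it to a cover, and compute it over an edge. If $V$ has no vertices, then $L_V$ is a torus with $\pi_2(X^A,L_V)=0$ and $V$ is realized by a Tate curve. From now on we assume that $V$ has a vertex.

\subsection{Lagrangian lifts}\label{sec:lifts}

For an edge $e$ put $M_e=u_e^\perp\subset M$. Choose $m_e\in M$ with $\langle m_e,u_e\rangle=1$, and put $N^e=m_e^\perp\subset N$. For a vertex $v$ put $M_v=\bigcap_{e\ni v}M_e$. Choose disjoint small closed balls $B_v$ around the vertices, each meeting $V$ in a tripod. A \emph{Lagrangian lift} is a closed graded Lagrangian $L=L_V\subset X^A$ of the following form, which is that of the standard constructions cited above.
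\begin{itemize}
\item Outside the balls, $L$ is the union over the edges of the sets $\{(q,p): q\in e,\ \langle p,u_e\rangle=c_e(q)\}$, for smooth functions $c_e$ with values in $\RR/\ZZ$.
\item Over $B_v$, in suitable integral coordinates, $L$ is the product of a Lagrangian pair of pants $P\subset T^*\RR^2/\ZZ^2$ with the torus $(M_v\otimes\RR)/M_v$.
\end{itemize}
Choose a point $q_e$ on each edge, outside the balls. The tori $K_e=L\cap F_{q_e}$ have $H_1(K_e)=M_e$, and they cut $L$ into pieces $L_v\cong P\times T^{n-2}$. We regard elements of $N_\CC$ as constant $1$-forms in the fiber directions. Restriction then identifies $N^e_\CC$ with $H^1(K_e;\CC)$.

Let $U\subset Q$ be an open neighborhood of $V\cup\bigcup B_v$ that deformation retracts onto $V$, and let $W=\pi_A^{-1}(U)$. Let $\wt V\subset\wt U$ be the universal covers, and let $\wt L\subset\wt W$ be the induced covers of $L\subset W$. We use the notation $q_e,K_e,L_v,\dots$ also for edges and vertices of the tree $\wt V$.

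\begin{lemma}\label{lem:H2}
The restriction $H^2(\wt L;\CC)\to\prod_{e\subset\wt V}H^2(K_e;\CC)$ is injective.
\end{lemma}
\begin{proof}
Since $H^2(P)=0$ and $H^1(P)\to H^1(\partial P)$ is injective, the K\"unneth formula shows that $H^2(L_v)\to H^2(\partial L_v)$ is injective. By Mayer--Vietoris, it remains to see that $\prod_vH^1(L_v)\to\prod_eH^1(K_e)$ is onto. Each map $H^1(L_v)\to H^1(K_e)$ is onto and $\wt V$ is a tree, so a preimage can be chosen vertex by vertex, moving away from a root.
\end{proof}

\subsection{Results from Lagrangian Floer theory}\label{sec:floer}

Give $L$ a spin structure and a $\CC^*$-local system $\xi_L$. Let $F$ be Hamiltonian isotopic to a fiber, with the translation-invariant spin structure and a $\Lambda_0^\times$-local system $\xi$. Local systems enter all operations through parallel transport along boundary arcs \cite{Cho08}. Series and operations are \emph{gapped}, meaning that their exponents lie in a discrete submonoid of $\RR_{\geq0}$. For $b\in\Omega^1(L)\hot\Lambda_+$ we write $\m^0_b=\sum_k\m^k(b,\dots,b)$. We call $b$ a \emph{bounding cochain} if $\m^0_b=0$.

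The following is established in \cite{FOOO09}. For the de Rham model see \cite[\S\S7--14]{Fuk10} and \cite[\S\S3, 14, 15]{Fuk25}, and also \cite{AFOOO26}.

\begin{theorem}\label{thm:floer}
Let $J$ be a tame almost complex structure on $X^A$.
\begin{enumerate}
\item There is a gapped filtered $A_\infty$ structure on $CF(L)=\Omega^\bullet(L)\hot\Lambda_0$ whose energy zero part is the de Rham algebra. It is homotopy equivalent to a canonical model on $H^\bullet(L;\Lambda_0)$.
\item A path of almost complex structures and perturbation data gives a pseudo-isotopy, and hence an $A_\infty$ isomorphism which is canonical up to homotopy. This isomorphism is the identity modulo $T^\hbar$ if all nonconstant disks along the path have area at least $\hbar$. The same statements hold modulo any $T^E$.
\item If $L\cap F$ is clean, there is a gapped $(CF(L),CF(F))$-bimodule
\[
CF(L,F)=\Omega^\bullet\bigl(L\cap F;\Theta\otimes\Hom(\xi_L,\xi)\bigr),
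\]
up to degree shifts and completion, where $\Theta$ is an orientation local system. Its energy zero part is the de Rham bimodule.
\item If $b$ is a bounding cochain, the $b$-deformed differential on $CF(L,F)$ squares to zero. Its cohomology over $\Lambda$, written $HF((L,b),(F,\xi))$, is unchanged by Hamiltonian isotopies of $F$, and by changes of auxiliary data when $b$ is transported by (2).
\end{enumerate}
\end{theorem}

Since $\pi_2(X^A,F)=0$, the algebra $CF(F)$ is just the de Rham algebra. By (2), we may regard all the bimodules as modules over one fixed model of $CF(L)$.

We also use the way in which these structures are built. Modulo $T^E$, each operation, pseudo-isotopy and continuation map is a pull-push of forms over perturbed moduli spaces of disks or strips of bounded area. The relations among them come from Stokes' theorem. The limit $E\to\infty$ is then taken by integrating pseudo-isotopies \cite[\S\S8, 12, 14]{Fuk10}. Finally, all the data can be pushed forward by a diffeomorphism $\phi$ for which $\phi_*J$ is tame \cite[\S13]{Fuk10}.

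\subsection{Localization and the universal cover}

In \cite[Lemma 3.1]{Hic25}, disks are constrained by a sequence of almost complex structures that shrink the fibers. We use a single structure that shrinks them towards $\partial W$; compare the locality arguments of \cite{GV23}. Fix a flat metric on $Q$. Choose a smooth $1$-Lipschitz function $\rho:U\to\RR_{>0}$ with $\rho\leq\operatorname{dist}(\cdot,Q\setminus U)$, and extend it by zero. Let $J_W$ be the compatible almost complex structure on $W$ with metric $\rho^{-2}|dq|^2+\rho^2|dp|^2$.

\begin{lemma}\label{lem:confine}
There is a constant $c>0$ with the following property. Let $J$ be tame on $W$ or on $X^A$, and equal to $J_W$ over $\{4^{-k-1}\delta\leq\rho\leq\delta\}$. Then a $J$-holomorphic disk or strip of area less than $ck$, with boundary over $\{\rho\geq\delta\}$, lies over $\{\rho>4^{-k}\delta\}$.
\end{lemma}
\begin{proof}
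The domain is simply connected, so the curve lifts to $N_\RR\times M_\RR$. If the conclusion fails, then for $j=1,\dots,k$ the lift passes through a point $(q_j,p_j)$ with $\rho(q_j)=\rho_j:=4^{-j}\delta$. Consider the Darboux charts
\[
q=q_j+\rho_jq',\qquad p=p_j+p'/\rho_j,\qquad |q'|,|p'|\leq\tfrac12 .
\]
On the $j$th chart we have $\rho_j/2\leq\rho\leq3\rho_j/2$. So the charts are disjoint, they miss the boundary of the curve, and on each the metric is within a factor $4$ of the Euclidean metric. By the monotonicity lemma \cite{Sik94}, each chart contains area at least a universal constant $c$.
\end{proof}

Take $J$ on $W$ to be tame and equal to $J_W$ outside a compact set. By Lemma~\ref{lem:confine}, the curves of area at most $E$ stay in a compact subset of $W$. They are exactly the curves of area at most $E$ in $X^A$ for any tame structure that agrees with $J$ on a sufficiently large compact subset of $W$. This also holds in compact families and for continuation strips. Thus, modulo each $T^E$, the constructions of Theorem~\ref{thm:floer} in $W$ are instances of the constructions in the closed manifold $X^A$. The usual passage to the limit gives Theorem~\ref{thm:floer} for $W$.

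\begin{lemma}\label{lem:compare}
If $(L,\xi_L)$ has a bounding cochain in $W$, then it has one in $X^A$.
\end{lemma}
\begin{proof}
Let $b$ be a bounding cochain in $W$. Fix a tame $J_0$ on $X^A$ that equals $J_W$ on a closed neighborhood of $L$. Monotonicity gives a lower bound $\hbar>0$ for the area of nonconstant disks, valid for all tame structures equal to $J_W$ on this neighborhood. Put $\eta=\min(\hbar,\val b)$.

For each $E$, the algebra in $W$ agrees modulo $T^E$ with the algebra in $X^A$ for some $J_E$. Join $J_E$ to $J_0$ by a path that is constant near $L$. Transporting $b$ along this path, and then to the canonical model for $J_0$, gives $b_E\in H^1(L;T^\eta\Lambda_0)$ with $\m^0_{b_E}\equiv0\bmod T^E$.

The components $f_i$ of the Maurer--Cartan map of the canonical model are power series over $\Lambda_0$. They therefore lie in the Tate algebra of the polydisc $H^1(L;T^\eta\Lambda_0)$. If they had no common zero, the Nullstellensatz would give $\sum g_if_i=1$ in that algebra. This would bound $\min_i\val f_i$ from above on the polydisc, contrary to the existence of the $b_E$. A common zero gives a bounding cochain.
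\end{proof}

\begin{lemma}\label{lem:cover}
The algebra $CF(L)$ in $W$ lifts to a gapped $A_\infty$ algebra $CF(\wt L)=\Omega^\bullet(\wt L)\hot\Lambda_0$, with no support condition on forms, and pullback of forms is a strict homomorphism. For $\tilde q\in\wt U$ over $q$, the module structure of $CF(L,F_q)$ extends to $CF(\wt L)$, defining $CF(\wt L,F_{\tilde q})$. Parts (2)--(4) of Theorem~\ref{thm:floer} hold for these structures.
\end{lemma}
\begin{proof}
A point of a Kuranishi chart of a moduli space $\mathcal M$ of disks is a map to $W$ from a simply connected nodal domain. It lifts uniquely to $\wt W$ once the image of the output point is lifted. So the covering space $\wt{\mathcal M}=\mathcal M\times_{\ev_0}\wt L$ has evaluation maps to $\wt L$ at every marked point. Pull back the Kuranishi structures and perturbations to $\wt{\mathcal M}$. Its boundary is the usual union of fiber products, now taken over $\wt L$. The lifted map $\ev_0$ is proper, being a base change of a proper map, so pull-push is defined on all forms. The $A_\infty$ relations are local over the output point and follow from Stokes' theorem as before.

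A strip with boundary on $L$ and $F_q$ has a unique lift with boundary on $\wt L$ and $F_{\tilde q}$. For the bimodule we therefore keep the same moduli spaces and lift only the evaluation maps to $L$. The same two observations apply to parametrized moduli spaces, to Hamiltonian images of fibers and to continuation strips. The integral formulas for the limit $E\to\infty$ apply to the lifted operations and commute with pullback.
\end{proof}

\subsection{Floer cohomology with a fiber over an edge}\label{sec:edge}

This subsection applies equally to $L\subset X^A$, $L\subset W$ and $\wt L\subset\wt W$. Let $q$ lie on an edge $e$, outside the balls. Then $K=L\cap F_q$ is a clean intersection with $H_1(K)=M_e$. Let $\sigma\in\Hom(M_e,\CC^*)$ be the holonomy of $\Theta\otimes\xi_L$ on $K$.

Fix $a\in\Lambda_0^\times$. For $x\in N^e\otimes\Lambda_+$ let $\xi_x$ be the local system on $F_q$ with
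\[
\xi_x(m_e)=a,\qquad \xi_x|_{M_e}=\sigma\exp(x).
\]
The corresponding bimodule is $\Omega^\bullet(K)\hot\Lambda_0$. For any $b\in\Omega^1(L)\hot\Lambda_+$, let $D_{b,x}$ be its $b$-deformed differential, which need not square to zero. With suitable sign conventions, the contribution of constant strips to $D_{b,x}$ is $d+(x-b)|_K\wedge$. All other contributions carry a positive power of $T$.

Let $s\in1+\Omega^0(K)\hot\Lambda_+$. Suppose that $\m^0_b$ and $D_{b,x}s$ vanish modulo $T^\lambda$, where $\lambda>0$. Let $o\in\Omega^2(L)$ and $r\in\Omega^1(K)$ be their coefficients of $T^\lambda$. The $A_\infty$ relations express $D_{b,x}^2$ as the action of $\m_b^0$. At order $\lambda$ they give
\begin{equation}\label{eq:cocycle}
do=0,\qquad dr=-o|_K .
\end{equation}
Adding $T^\lambda(c,\delta,f)$ to $(b,x,s)$, where $c\in\Omega^1(L)$, $\delta\in N^e_\CC$ and $f\in\Omega^0(K)$, has the effect
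\begin{equation}\label{eq:change}
(o,r)\longmapsto\bigl(o+dc,\ r+df+(\delta-c)|_K\bigr).
\end{equation}

The existence half of the next lemma follows the proof of faithfulness in \cite{Hic22}.

\begin{lemma}\label{lem:edge}
Let $b$ be a bounding cochain. For each $a\in\Lambda_0^\times$ there is exactly one $\xi$ with $\xi(m_e)=a$ and $HF((L,b),(F_q,\xi))\neq0$. It is $\xi_x$, for any $x$ such that $D_{b,x}s=0$ has a solution $s\in1+\Omega^0(K)\hot\Lambda_+$.
\end{lemma}
\begin{proof}
At every order $o=0$, so $r$ is closed. Since $N^e_\CC\cong H^1(K)$, formula \eqref{eq:change} lets us cancel $r$ by a choice of $\delta$ and $f$. Induction over a discrete monoid containing all exponents produces $(x,s)$ with $D_{b,x}s=0$.

Suppose $\xi(m_e)=a$. If $\xi|_{M_e}\not\equiv\sigma\bmod\Lambda_+$, then the Floer complex reduces to the de Rham complex of a nontrivial rank one local system on a torus. That complex is acyclic, and so by gappedness is the Floer complex.

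Otherwise $\xi=\xi_{x'}$ for some $x'$. Since $s$ is closed, the right action of $CF((F_q,\xi_x),(F_q,\xi_{x'}))$ on $s$ is a chain map up to sign. Restrict it to constant forms:
\[
\Bigl(\textstyle\bigwedge^\bullet N^e_\CC\otimes\Lambda_0,\ (x'-x)\wedge\Bigr)\longrightarrow\bigl(\Omega^\bullet(K)\hot\Lambda_0,\ D_{b,x'}\bigr).
\]
Modulo $\Lambda_+$ this is the inclusion of constant forms on $K$, which is a quasi-isomorphism. By gappedness the map itself is a quasi-isomorphism. Over $\Lambda$, the Koszul complex on the left has nonzero cohomology exactly when $x'=x$.
\end{proof}

\section{$B$-side: Realizations of a Tree}\label{sec:B}

Let $\wt W^B$ be the pullback of $X^B$ to $\wt U$. The developing map $\wt U\to N_\RR$ lifts to a local isomorphism $z:\wt W^B\to\Hom(M,\Lambda^*)$. A \emph{realization of $\wt V$} is a closed analytic curve in $\wt W^B$ with tropicalization $\wt V$ and all weights one. The preimage of a realization of $V$ is an example. We show that these curves embed in $\PP^1$, and then compare two of them. We write $z^m$ for characters, and $\theta^u$ for the point $m\mapsto\theta^{\langle m,u\rangle}$.

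We use semistable reduction and the slope formula for Berkovich curves \cite{BPR13,Duc}. The normalization of an analytic curve has a locally finite skeleton through which $\trop$ factors. On this skeleton $\trop$ is piecewise linear and balanced. The slopes of $\val z^m$ at a point are the orders of the reduction of $z^m$ on the residue curve. The weight of an edge $e$ in the image is the sum of the stretching factors of the segments above it. Equivalently, it is the degree of $z^{m_e}$ on the part of the curve above $e$.

\subsection{Recognizing and uniformizing realizations}

\begin{lemma}\label{lem:recognize}
Let $Y$ be a closed analytic subset of $X^B$ or $\wt W^B$ lying over the union of the edges and the balls $B_v$. Suppose that, over the part of each edge $e$ outside the balls, $z^{m_e}$ maps the $\Lambda$-points of $Y$ bijectively to those of the corresponding annulus. Then the one-dimensional part of $Y$ is a realization.
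\end{lemma}
\begin{proof}
Outside the balls $Y$ has dimension one. It has weight one there, since the characteristic is zero. A component of higher dimension would lie over a single ball. It would then be proper and contained in an affinoid, which is impossible.

Over $B_v$, the tropicalization of the one-dimensional part is a finite balanced graph with the same three weighted ends as the tripod. Extend these ends to rays. A linear function in $M_v$ is constant on the rays, so by balancing and the maximum principle it is constant on the graph. We obtain a plane tropical curve whose Newton polygon is the unit triangle. This is a tropical line, and its rays force it to be the tripod.
\end{proof}

\begin{lemma}\label{lem:uniform}
The normalization of a realization $Y$ of $\wt V$ has skeleton $\wt V$ and embeds in $\PP^1$. Let $\tau\subset\wt V$ be a finite subtree whose leaves are interior to edges. For each leaf $p$, let $u_p$ be the outward direction and let $a_p$ be a $\Lambda$-point lying beyond $p$. If $s,t$ lie over points of $\tau$ at distance at least $R$ from all leaves, then
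\begin{equation}\label{eq:product}
\frac{z(s)}{z(t)}\cdot\prod_p\Bigl(\frac{s-a_p}{t-a_p}\Bigr)^{-u_p}\equiv1\mod T^R .
\end{equation}
\end{lemma}
This is a truncated form of the product formulas of Manin and Drinfeld \cite{MD73}.
\begin{proof}
Replace $Y$ by its normalization. Since the weights are one, exactly one germ of a noncontracted segment of the skeleton lies over each tangent direction of $\wt V$. The only linear relation among the directions at a point of $\wt V$ is that their sum is zero. By balancing, all the germs over this point therefore start at the same point of $Y$. Hence the noncontracted segments form a copy of $\wt V$.

At a point $\zeta$ of this copy, choose $m$ whose nonzero slopes are $1$ and $-1$. The reduction of $z^m$ at $\zeta$ has degree one, so the residue curve is $\PP^1$. Let $O$ be a component of $Y\setminus\wt V$. It is not a proper curve, as $z$ is nonconstant. Since $\trop$ is constant on $O$, its boundary is a single point $\zeta$. Rescale the function $z^m$ chosen at $\zeta$ to have absolute value one on $O$. No point of $O$ maps to the Gauss point, since some slope there would be nonzero. So $z^m$ maps $O$ properly to a residue disc, with degree one, and $O$ is a disc. Thus $Y$ has genus zero and skeleton $\wt V$.

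The part $Y_\tau$ over $\tau$ is therefore the complement in $\PP^1$ of one open disc for each leaf. A unit $\varphi$ on $Y_\tau$ of constant absolute value has a Mittag-Leffler expansion $c(1+\sum_p\varphi_p)$, where $\varphi_p$ is analytic off the $p$th disc and $|\varphi_p|<1$. The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
\varphi(s)/\varphi(t)\equiv1\mod T^R .
\end{equation}
Normalize embeddings $Y_\tau\to\PP^1$ to send three fixed points to $0,1,\infty$. The ratio of two of them is a unit of constant absolute value on their common domain. By \eqref{eq:schwarz}, they converge locally uniformly as $\tau$ exhausts $\wt V$. The valuations of cross-ratios are determined by the metric of $Y$ and do not depend on $\tau$, so the limit is an embedding.

Finally, $z^m(s)\prod_p(s-a_p)^{-\langle m,u_p\rangle}$ is a unit on $Y_\tau$ whose valuation has slope zero at every leaf. Its absolute value is therefore constant, and \eqref{eq:schwarz} gives \eqref{eq:product}.
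\end{proof}

Write $[s,t;a,a']=\frac{(s-a)(t-a')}{(s-a')(t-a)}$. If the geodesics $(s,t)$ and $(a,a')$ in the Berkovich line are at distance $d>0$, then
\begin{equation}\label{eq:cross}
[s,t;a,a']=1-\chi,\qquad\text{where }\chi=[s,a;t,a']\text{ has }\val\chi=d .
\end{equation}

\subsection{Comparing two realizations at a vertex}

On a realization $Y$ of $\wt V$, the function $z^{m_e}$ is a coordinate on the annulus over $e$. So there is a unique \emph{marked point} $t_e$ over $q_e$ with
\[
z(t_e)=T^{q_e}\kappa_e(Y),\qquad \kappa_e(Y)\in\Hom(M,\Lambda_0^\times),\qquad \kappa_e(Y)(m_e)=1 .
\]
Call the segments $[v,q_e]$ \emph{half-edges}, and let $\eps>0$ be the least lattice length of a half-edge.

\begin{proposition}\label{prop:vertex}
Let $Y,Y'$ be realizations of $\wt V$ and let $\lambda\geq0$. Suppose that $\kappa_e(Y)\equiv\kappa_e(Y')\bmod T^\lambda$ for every edge $e$. Then for each vertex $v$ there is $\xi_v\in\Hom(M,\Lambda_0^\times)$, with $\xi_v\equiv1\bmod T^\lambda$, such that
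\[
\kappa_e(Y)/\kappa_e(Y')\equiv\xi_v\mod T^{\lambda+\eps}\qquad\text{on }M_e
\]
for all three edges $e$ at $v$.
\end{proposition}
\begin{proof}
Primes denote quantities attached to $Y'$. The marked points of $Y$ and of $Y'$ span the same metric tree, namely $\wt V$ with a leg at each $q_e$. Corresponding cross-ratios $\chi,\chi'$ of marked points thus have equal valuations. Put
\[
\nu=\inf_\chi\val(\chi/\chi'-1)\in[0,\infty].
\]

\emph{Step 1: expansion at a vertex.} Let $e_1,e_2,e_3$ be the edges at $v$, with outgoing directions $u_j$ and marked points $t_j$. Let $a_j$ be the marked point of one of the two other edges at the far end of $e_j$. In the coordinate with $(a_1,a_2,a_3)=(0,1,\infty)$, put
\[
\theta_1=t_1,\qquad\theta_2=1-t_2,\qquad\theta_3=1/t_3,\qquad\Phi(t)=t^{u_1}(1-t)^{u_2}.
\]
The number $\theta_j=\theta_{v,e_j}$ is a cross-ratio of four marked points, one on each of the four branches at the ends of the half-edge $[v,q_{e_j}]$. Its valuation is the length of that half-edge.

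Apply \eqref{eq:product}, taking the $a_p$ to be marked points. By balancing, the directions $u_p$ in the $i$th branch at $v$ sum to $u_i$. Hence
\[
z(t_j)=\frac{z(t_1)}{\Phi(t_1)}\,\Phi(t_j)\,\lim_\tau\prod_{i=1}^3\ \prod_{p\text{ in branch }i}[t_j,t_1;a_p,a_i]^{u_p}.
\]
By \eqref{eq:cross}, each nontrivial bracket is $1-\chi$ for a cross-ratio $\chi$ of marked points with $\val\chi\geq\eps$. Also, $\Phi(t_j)$ is $\theta_j^{u_j}$ times a sign and a power of $1-\theta_j$. For all these factors, $(1-\chi)/(1-\chi')\equiv1\bmod T^{\nu+\eps}$. Dividing by the same formula for $Y'$ gives
\begin{equation}\label{eq:vertex}
\kappa_{e_j}(Y)/\kappa_{e_j}(Y')\equiv\xi_v\cdot(\theta_j/\theta_j')^{u_j}\mod T^{\nu+\eps},\qquad j=1,2,3,
\end{equation}
with $\xi_v\in\Hom(M,\Lambda_0^\times)$ independent of $j$.

Put $\nu_1=\min(\lambda,\nu+\eps)$. The left side of \eqref{eq:vertex} is $1$ modulo $T^{\nu_1}$. Any two of the $u_j$ extend to a basis of $N$. Comparing the three congruences therefore gives
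\begin{equation}\label{eq:theta}
\theta_j/\theta'_j\equiv1\quad\text{and}\quad\xi_v\equiv1\mod T^{\nu_1}.
\end{equation}

\emph{Step 2: the $\theta_{v,e}$ control all cross-ratios.} Take a finite connected set of vertices. Let $S$ consist of the points $t_j$ and $a_j$ attached to these vertices. Any four marked points lie in such a set $S$. The tree spanned by $S$ is trivalent, and its internal edges are the half-edges at the chosen vertices. Both configurations therefore specialize to the same zero-dimensional boundary stratum of $\overline M_{0,S}$.

The space $\overline M_{0,S}$ is smooth, with normal crossings boundary \cite{Knu83}. At this stratum, $\theta_{v,e}$ vanishes simply on the boundary divisor of its half-edge and on no other. So the $\theta_{v,e}$ are local coordinates. A cross-ratio is invertible on $M_{0,S}$, so it is a monomial in these coordinates times a unit of $\CC[[\theta_{v,e}]]$. Thus \eqref{eq:theta} implies $\chi/\chi'\equiv1\bmod T^{\nu_1}$ for every $\chi$.

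We conclude that $\nu\geq\min(\lambda,\nu+\eps)$, so $\nu\geq\lambda$ and $\nu_1=\lambda$. The proposition follows from \eqref{eq:vertex} and \eqref{eq:theta}, since $u_j$ vanishes on $M_{e_j}$.
\end{proof}

\section{Unobstructedness and Realizability}\label{sec:main}

We now pass from bounding cochains to curves. We do this on $\wt L$ as well as on $L$, because the statement for $\wt L$ is used to prove the converse.

\subsection{The support of a bounding cochain}

For a bounding cochain $b$ on $L\subset X^A$ or on $\wt L\subset\wt W$, let $\Supp(b)$ be the set of points $T^q\xi$ of $X^B$ or $\wt W^B$ at which the Floer cohomology with $(F_q,\xi)$ is nonzero.

\begin{proposition}\label{prop:support}
$\Supp(b)$ is a closed analytic subset. Its one-dimensional part $Y(b)$ is a realization of $V$ or $\wt V$, respectively.
\end{proposition}
\begin{proof}
Fix $q$. Let $F$ be a small Hamiltonian perturbation of $F_q$ that is transverse to $L$. Choose closed $1$-forms $\alpha_w$ on $F$, linear in $w\in N_\RR=H^1(F;\RR)$, such that $\alpha_w$ represents $w$ and vanishes on a fixed neighborhood of $F\cap L$. For small $w$, the graph $F^w$ of $\alpha_w$ in a Weinstein neighborhood is Hamiltonian isotopic to $F_{q+w}$.

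Translation by $\alpha_w$, cut off in the cotangent directions, is a compactly supported diffeomorphism $\phi_w$ taking $F$ to $F^w$. If the cutoff region is thin enough, $\phi_w$ is the identity near $L$. For $w$ in a small polytope $\Delta$ around $0$, we have $\phi_w^*\omega(\zeta,J\zeta)\geq\frac12\omega(\zeta,J\zeta)$ for all tangent vectors $\zeta$.

Use the data pushed forward by $\phi_w$ for the pair $(L,F^w)$. The disks on $L$ keep their areas and evaluation maps along the path $\phi_{tw}$. So the resulting pseudo-isotopy of $CF(L)$, or of $CF(\wt L)$, is constant, and $b$ is transported to itself. The area of a strip changes by the integral of $\alpha_w$ over its boundary arc in $F$. (This fixes the sign in our identification $H_1(F_q)=M$.)

Join the intersection points to a base point of $F$ by paths, so that each class $\beta$ of strips has a boundary class $\partial\beta\in M$. After rescaling generators, the differential for $(F^w,\xi)$ has matrix entries
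\[
\sum_\beta n_\beta\,T^{\omega(\beta)}y^{\partial\beta},\qquad y=T^w\xi .
\]
Here $n_\beta\in\Lambda_0$ includes the insertions of $b$ and does not depend on $(w,\xi)$. The taming inequality gives $\omega(\beta)+\langle\partial\beta,w\rangle\geq\frac12\omega(\beta)-\mathrm{const}$ on $\Delta$. By Gromov compactness, the entries converge on the affinoid domain over $\Delta$. By Theorem~\ref{thm:floer}(4), the support over $q+\Delta$ is the locus where the rank of this matrix is less than half its size. This locus is cut out by minors, so $\Supp(b)$ is a closed analytic subset.

Fibers disjoint from $L$ have zero Floer cohomology. Together with Lemma~\ref{lem:edge}, this verifies the hypotheses of Lemma~\ref{lem:recognize}.
\end{proof}

\subsection{Constructing the bounding cochain}

We work in $W$ and $\wt W$. Apply Section~\ref{sec:edge} at all the points $q_e$, with $a=1$, and write $\sigma_e$ for the character $\sigma$. Let $G$ be a discrete monoid containing the exponents of $CF(L)$ and of the finitely many bimodules $CF(L,F_{q_e})$. By Lemma~\ref{lem:cover}, it also contains those of their lifts. A \emph{solution modulo $T^\lambda$}, on $L$ or on $\wt L$, is a collection $(b,x_e,s_e)$ with exponents in $G$ such that
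\[
\m^0_b\equiv0\quad\text{and}\quad D_{b,x_e}s_e\equiv0\mod T^\lambda\qquad\text{for every edge }e .
\]
If $\lambda$ is the least positive element of $G$, then $b=0$, $s_e=1$ is such a solution for any choice of the $x_e$.

\begin{lemma}\label{lem:tree}
A solution modulo $T^\lambda$ on $\wt L$ can be made exact by changing terms of order at least $\lambda$. For an exact solution, $\kappa_e(Y(b))|_{M_e}=\sigma_e\exp(x_e)$.
\end{lemma}
\begin{proof}
At each order, \eqref{eq:cocycle} shows that $o$ is closed and is exact on every $K_e$. By Lemma~\ref{lem:H2} it is exact, so we can cancel it by changing $b$. The forms $r_e$ are then closed, and we cancel them by changing $x_e$ and $s_e$. Induction over $G$ proves the first claim. The second follows from Lemma~\ref{lem:edge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:support} shows that (1) implies (2). Conversely, let $C$ be a realization of $V$, and let $\wt C\subset\wt W^B$ be its preimage. The character $\kappa_e(\wt C)$ depends only on the image of $e$ in $V$.

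\emph{The local system.} First take $\xi_L$ trivial. Lemma~\ref{lem:tree} gives a realization $Y$ of $\wt V$ with $\kappa_e(Y)|_{M_e}\equiv\sigma_e\bmod\Lambda_+$. Apply Proposition~\ref{prop:vertex} to $\wt C$ and $Y$ with $\lambda=0$. For each vertex $v$ of $V$, we get a character $M\to\CC^*$ that restricts to the reduction of $\kappa_e(\wt C)/\sigma_e$ on $M_e$ for all three edges at $v$. These characters define local systems on the pieces $L_v$ which are isomorphic along the $K_e$. Glue them, and take the result as $\xi_L$. With the new characters $\sigma_e$, we now have
\[
\kappa_e(\wt C)|_{M_e}=\sigma_e\exp(x_e)\qquad\text{for unique }x_e\in N^e\otimes\Lambda_+ .
\]
We keep these $x_e$ fixed, and enlarge $G$ to contain their exponents.

\emph{The relative obstruction.} Suppose that $(b,x_e,s_e)$ is a solution on $L$ modulo $T^\lambda$, where $0<\lambda\in G$. Let $K=\bigsqcup K_e$, and let $(o,r)\in\Omega^2(L)\oplus\Omega^1(K)$ be the errors at order $\lambda$. Use the relative de Rham complex with differential
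\[
\partial(\alpha,\beta)=(d\alpha,\,-\alpha|_K-d\beta).
\]
By \eqref{eq:cocycle}, $(o,r)$ is a cocycle. By \eqref{eq:change}, changing $b$ and the $s_e$ adds an arbitrary coboundary $\partial(c,-f)$. So we can continue to the next element of $G$, without changing the $x_e$, provided that
\[
[(o,r)]\in H^2(L,K)=\bigoplus_vH^2(L_v,\partial L_v)
\]
vanishes.

\emph{Vanishing of the obstruction.} Pull the solution back to $\wt L$, and use Lemma~\ref{lem:tree} to make it exact. Call the result $(\tilde b,\tilde x_e,\tilde s_e)$, and let $(c,\delta_e,f_e)$ be the change made at order $\lambda$. On $\wt L$, formula \eqref{eq:change} gives
\begin{equation}\label{eq:lifted}
(o,r)=-\partial(c,-f)-(0,\delta).
\end{equation}
The realizations $Y(\tilde b)$ and $\wt C$ satisfy
\[
\kappa_e(Y(\tilde b))/\kappa_e(\wt C)=\exp(\tilde x_e-x_e)=1+T^\lambda\delta_e+\text{higher order terms}
\]
on every edge of $\wt V$. Fix a vertex $v$ of $\wt V$. Let $\xi_v$ be given by Proposition~\ref{prop:vertex}, and let $w\in N_\CC$ be the coefficient of $T^\lambda$ in $\log\xi_v$. Then $\delta_e|_{K_e}=w|_{K_e}$ for all three edges at $v$. The form $w$ is closed on $L_v$, so $(0,\delta)=-\partial(w,0)$ on $(L_v,\partial L_v)$. By \eqref{eq:lifted}, $(o,r)$ is exact there. Every piece of $L$ is the diffeomorphic image of a piece of $\wt L$. Hence all components of $[(o,r)]$ vanish.

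Induction over $G$ gives a bounding cochain for $(L,\xi_L)$ in $W$. Lemma~\ref{lem:compare} then gives one in $X^A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
We may assume $V$ is connected. The lift is a graded, hence orientable, $3$-manifold, so it is spin. It is unobstructed by \cite[Theorem B]{Hic25}, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Examples}\label{sec:ex}

We begin with unobstructed lifts that need not be rigid, and then construct rigid curves with obstructed lifts.

\begin{example}
Let $V=V_1\cap V_2$ be a connected intersection of tropical hypersurfaces in a tropical abelian threefold, with a pair-of-pants decomposition. Assume that each open edge $e$ lies in the interiors of weight one facets of $V_1$ and $V_2$ whose conormals form a basis of $M_e$. Such intersections appear in \cite[Example 4.1]{Hic25} as a source of nonrigid curves.

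The preimage of $V_i$ in $N_\RR$ is the corner locus of a quasi-periodic function $\min_m(a_m+\langle m,q\rangle)$. The series $\sum T^{a_m}z^m$, summed over its affine pieces, is quasi-periodic under $T^\Gamma$ and so defines a hypersurface in $X^B$. Over an open edge of $V$, the two initial forms are binomials that cut out a reduced coset of a one-dimensional subtorus. By Hensel's lemma, the intersection of the hypersurfaces has weight one there. So $V$ is $B$-realizable, and $L_V$ is unobstructed for a suitable local system.
\end{example}

Our counterexamples are Abel--Jacobi curves \cite{MZ08,BF11}; the Lagrangian lift of the genus three curve $K_4$ is studied in \cite{Cor25}. The obstruction is of the same kind as Speyer's well-spacedness condition \cite{Spe14}.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $\mathcal G$ be a $3$-connected planar trivalent graph of genus $n\geq4$, for example the prism over an $(n-1)$-gon. Its $n+1$ faces are bounded by simple cycles. Two of these cycles are either disjoint or share exactly one edge. Since $K_5$ is not planar, some two faces $f,f'$ are disjoint. Choose edge lengths $\ell_e>0$ such that the shortest path between $f$ and $f'$ is unique, as holds for generic lengths. Let $d$ be the length of this path.

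Put $M=H_1(\mathcal G;\ZZ)$. It is generated by the oriented faces, subject only to the relation that their sum is zero. Define $u_e\in N$ by $\langle m,u_e\rangle=m(e)$. Let $\Gamma$ be the lattice of vectors $\sum_e\ell_e\gamma(e)u_e$ with $\gamma\in M$. Then $Q$ is the tropical Jacobian of $\mathcal G$. The Abel--Jacobi map sends $e$ to a segment with displacement $\ell_eu_e$.

This map is injective. Indeed, two points with the same image would be the only zero and the only pole, both simple, of a piecewise linear function with integer slopes. As $\mathcal G$ has no bridges, at least two edge germs leave the set where this function is maximal, which is a contradiction. Let $V\cong\mathcal G$ be the image.

\emph{Pair-of-pants decomposition.} Write cycles as combinations of faces. If $a_1,a_2,a_3$ are the coefficients of the three faces at a vertex, the outgoing directions are the functionals $a_2-a_3$, $a_3-a_1$ and $a_1-a_2$. Any two of these extend to a basis of $N$. We also see that the faces not containing $e$ form a basis of $M_e$, and that the faces not containing $v$ form a basis of $M_v$.

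\emph{Rigidity.} A deformation $(\delta_e)$ satisfies $\sum_e\delta_e\gamma(e)\gamma'(e)=0$ for all cycles $\gamma,\gamma'$. Taking $\gamma,\gamma'$ to be the two faces along an edge $e$ gives $\delta_e=0$.

\emph{The lift is spin.} Record a spin structure near $K_e$ by its difference $\varsigma_e\in\Hom(M_e,\pm1)$ from the translation-invariant one. On $L_v=P\times T^{n-2}$, take the product of the planar spin structure on $P$ with the invariant one on the torus. It is bounding on all three circles of $\partial P$. By twisting it with characters of $M$, we obtain every triple $(\varsigma_{e_1},\varsigma_{e_2},\varsigma_{e_3})$ which agrees on $M_v$ and satisfies
\[
\varsigma_{e_1}(m_1)\,\varsigma_{e_2}(m_2)\,\varsigma_{e_3}(m_3)=-1 .
\]
Here the $m_i\in M_{e_i}$ generate $M_{e_i}/M_v$ and have sum zero; the product does not depend on their choice.

Define $\varsigma_e$ on the basis of faces not containing $e$ by giving $f$ the value $-1$ and every other face the value $1$. At a vertex $v$, let $f_i$ be the face at $v$ that does not contain $e_i$. Take $m_1=f_1$, $m_2=f_2$, and let $m_3$ be the sum of all the remaining faces. Every face occurs exactly once, so the product is $-1$. The spin structures on the pieces therefore glue.

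\emph{Non-realizability.} Suppose that $C$ realizes $V$, and apply Lemma~\ref{lem:uniform} to its preimage $\wt C$. The valuation of $z^f$ has slope one along the lifts of the cycle $f$, which are disjoint lines $A\subset\wt V$, and slope zero elsewhere.

Choose a $\Lambda$-point $t$ lying over an interior point of an edge in a lift of $f'$. Let $s$ be its image under the deck transformation that goes once around $f'$. Since the two cycles are disjoint,
\begin{equation}\label{eq:period}
z^f(s)/z^f(t)=T^{\sum_e\ell_ef(e)f'(e)}=1 .
\end{equation}
Now take $R>d$ and a large subtree $\tau$. Each line $A$ meeting $\tau$ leaves it at two leaves. Choose the corresponding points $a_A^\pm$ to lie over $A$. Then \eqref{eq:product} reads
\[
z^f(s)/z^f(t)\equiv\prod_A[s,t;a_A^+,a_A^-]\mod T^R .
\]
The geodesic $(s,t)$ meets $\wt V$ in a segment $I$ that covers $f'$ once. By \eqref{eq:cross}, the factor indexed by $A$ differs from $1$ by an element of valuation $\operatorname{dist}(I,A)$. A path from $I$ to $A$ projects to a path from $f'$ to $f$, so this distance is at least $d$. The shortest such path starts at a vertex, and that vertex has exactly one lift in $I$. So equality holds for exactly one $A$. It follows that $\val(z^f(s)/z^f(t)-1)=d$, contradicting \eqref{eq:period}.

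Thus $V$ is not $B$-realizable. By Theorem~\ref{thm:main}, $L_V$ is obstructed for every spin structure and every rank one $\CC^*$-local system.
\end{proof}

\begin{example}
The smallest case is the triangular prism in its four-dimensional Jacobian, with $f,f'$ the two triangles. Its lift is obstructed whenever one of the three edges joining the triangles is strictly shorter than the other two.
\end{example}

\end{document}
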